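# Exact reciprocity and a Gaussian law at every modulus for twisted first moments of GL(2) L-functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dasgupta, Khan and Tang proved a three-term reciprocity relation for twisted first moments $M_f(p,r;q)$ of GL(2) $L$-functions. It concerns level 1, prime $p,q,r$ and the central point, and for Maass forms it is only asymptotic. We prove an exact relation for holomorphic and Maass cusp forms of any level and nebentypus, all pairwise coprime $p,q,r$, and all complex $s$. We also prove that these moments become Gaussian as the twist varies, for a single modulus $q\to\infty$ with no restriction on $q$. This proves the Mazur–Rubin conjecture on the normal distribution of modular symbols with fixed denominator, and its extension by Drappeau and Nordentoft to Maass newforms.

## 1. Introduction

### 1.1 The moments

A *cusp form of level $N$* means a cusp form for $\Gamma_1(N)$,
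$$f(x+iy)=\sum_{n\ne0}\lambda_f(n)|n|^{-1/2}W(ny)e(nx),$$
of one of the following types.

| type | parameter $\nu$ | $W(t)$ |
|---|---|---|
| $y^{k/2}\times$ holomorphic, weight $k\ge1$ | $(k-1)/2$ | $t^{k/2}e^{-2\pi t}\mathbf 1_{t>0}$ |
| Maass, weight $k=0$ | $\lvert\Re\nu\rvert<1/2$ | $\lvert t\rvert^{1/2}K_\nu(2\pi\lvert t\rvert)$ |
| Maass, weight $k=1$ | $\nu\in i\mathbb R\setminus\{0\}$ | $\lvert t\rvert\,(K_{\nu+1/2}+\operatorname{sgn}(t)K_{\nu-1/2})(2\pi\lvert t\rvert)$ |

In the first case we set $\lambda_f(n)=0$ for $n<0$. For $\gamma\in SL_2(\mathbb R)$ with bottom row $(c,d)$, put $(f|\gamma)(z)=\big(\frac{cz+d}{|cz+d|}\big)^{-k}f(\gamma z)$. For $\sigma\in SL_2(\mathbb Z)$, put
$$f_\sigma(z)=(f|\sigma)(Nz).$$
This is a cusp form of level $N^2$. It depends only on the bottom row of $\sigma$ modulo $N$, so only finitely many forms $f_\sigma$ occur.

For $x\in\mathbb Q$ the series
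$$L^\pm(s,f,x)=\sum_{n\ge1}\lambda_f(\pm n)e(\pm nx)n^{-s}$$
continue to entire functions (Lemma 3). Write $L=L^+$. For $(pr,q)=1$ put
$$M_f(s;p,r;q)=L(s,f,\bar pr/q),\qquad M_f(p,r;q)=M_f(\tfrac12;p,r;q).$$

For a newform with nebentypus $\psi$, normalised by $\lambda_f(1)=1$, this is a twisted first moment:
$$M_f(s;p,r;q)=\frac1{\varphi(q)}\sum_{\chi\bmod q}\chi(p)\bar\chi(r)\,\tau(\chi^*)L(s,f\otimes\overline{\chi^*})\,w(s,\chi).\tag{1.1}$$
Here $\chi^*\bmod q^*$ is the primitive character inducing $\chi$, $L(s,f\otimes\chi)=\sum\lambda_f(n)\chi(n)n^{-s}$, and
$$w(s,\chi)=\sum_{n_1n_2n_3=q/q^*}(\mu\chi^*)(n_1)\,(\mu\psi\overline{\chi^*})(n_2)\,n_2^{1-2s}\lambda_f(n_3)n_3^{1-s}.$$
This is the Birch–Stevens formula (cf. [N1, §3.2]). It follows from orthogonality, the Hecke relations, and the identity
$$\sum_{b\bmod q}\chi(b)e(bn/q)=\tau(\chi^*)\sum_{m\mid(n,q/q^*)}m\,(\mu\chi^*)\big(\tfrac q{mq^*}\big)\overline{\chi^*}\big(\tfrac nm\big).$$
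For $N=1$, $q$ prime and $s=\frac12$, formula (1.1) is exactly the moment studied in [DKT].

### 1.2 Previous results

**Reciprocity.** Following work of Conrey, Young and Bettin [B] on Dirichlet $L$-functions, Dasgupta, Khan and Tang [DKT] evaluated
$$M_f(p,r;q)-M_f(-q,r;p)-M_f(-p,q;r)$$
for $N=1$ and distinct odd primes $p,q,r$. Their formula is exact for holomorphic forms. For Maass forms it is an asymptotic series in the range $pr<q^{1-\varepsilon}$. They ask for an extension to higher level.

For holomorphic forms of even weight, exact central identities are also in [BD] and [N1]. The latter treats every element of $\Gamma_0(N)$ and the Fricke involution. For Maass forms of general level, Drappeau and Nordentoft [DN] and Bettin, Drappeau and Lee [BDL] prove regularity and growth estimates for the defect $L(\frac12,f,\gamma x)-L(\frac12,f,x)$. The authors of [BDL] note that they have no explicit expression for it.

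**Distribution.** Mazur and Rubin [MR, Conjecture 4.3] conjectured, for $f$ attached to an elliptic curve, that the values $L(\frac12,f,a/q)/\sqrt{\log q}$ with $(a,q)=1$ become Gaussian as $q\to\infty$. The Maass analogue is [DN, Conjecture 1.1].

This is known after averaging over $q\le Q$. The averaged statement is due to Petridis and Risager [PR], with extensions in [N2, BD, DN] and in full generality in [BDL]. For an individual $q$ the question is recorded as open in [BDL, §1]. The best result was the second moment for prime $q$ [BFKMMS, Theorem 9.2]. Related second moments for general $q$ are in [MQW, P].

### 1.3 New results

Let $U(a,b,Z)$ be Tricomi's confluent hypergeometric function, and put
$$\Psi_s(Z)=Z^{s+\nu}U(s+\nu,1+2\nu,Z),\qquad c_j(s)=\frac{(-1)^j(s+\nu)_j(s-\nu)_j}{j!}.$$
For example, $\Psi_{1/2}(Z)=\sqrt{Z/\pi}\,e^{Z/2}K_\nu(Z/2)$. The function $\Psi_s$ is entire in $s$ and $\nu$. By [DLMF, 13.7.3], locally uniformly in $s$,
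$$\Psi_s(Z)=\sum_{0\le j<J}c_j(s)Z^{-j}+O_J(|Z|^{-J})\qquad(|\arg Z|\le\pi,\ |Z|\gg1).\tag{1.2}$$

Define
$$R^\pm(s,g,x;Z)=\sum_{n\ge1}\frac{\lambda_g(\pm n)e(\pm nx)}{n^s}\big(\Psi_s(nZ)-1\big).$$
Since $\sum_{|n|\le X}|\lambda_g(n)|^2\ll X$, this series converges absolutely for $\Re s>0$. For rational $x$, inserting (1.2) continues it to an entire function. Finally put
$$\Omega(s)=(2\pi)^{2s-2}\Gamma(1-s+\nu)\Gamma(1-s-\nu),$$
$$G_+(s)=-\big(e^{-i\pi s}+(-1)^ke^{i\pi s}\big)\Omega(s),\qquad G_-(s)=\big(e^{i\pi\nu}+(-1)^ke^{-i\pi\nu}\big)\Omega(s).$$

**Theorem A (exact reciprocity).** *Let $f$ be a cusp form of level $N$, and let $p,q,r$ be pairwise coprime positive integers. Choose $\sigma=\begin{pmatrix}a&b\\p&d\end{pmatrix}\in SL_2(\mathbb Z)$ with $aq\equiv-r \pmod p$, and put*
$$g=f_\sigma,\quad X=\frac{2\pi q}{Npr},\quad y'=-\frac d{Np},\quad x'=y'-\frac q{Npr},\quad \omega=(-1)^k\Big(\frac{r\sqrt N}q\Big)^{2s-1}.$$
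*Then, as meromorphic functions of $s\in\mathbb C$,*
$$\begin{aligned}&M_f(s;p,r;q)-M_f(s;-q,r;p)-\omega L(s,g,x')\\&\qquad=\omega R^+(s,g,x';iX)+(p\sqrt N)^{1-2s}\sum_\pm G_\pm(s)R^\pm(1-s,g,y';\mp iX).\end{aligned}$$
*The three series on the right converge absolutely for $0<\Re s<1$.*

The denominator of $x'$ divides $Nr$, and $g$ is a linear combination of dilates of newforms. So the third term on the left is a combination of moments (1.1) with moduli dividing $Nr$. When $(pq,N)=1$ it is a single moment, as we now state.

Let $f^\vee(z)=\overline{f(-\bar z)}$. For a newform and $\sigma_0=\begin{pmatrix}0&-1\\1&0\end{pmatrix}$, Atkin–Lehner theory gives $f_{\sigma_0}=\eta_ff^\vee$ with $|\eta_f|=1$. Put $\beta_\pm=G_\pm(\frac12)$. For the three types of form, respectively,
$$(\beta_+,\beta_-)=(i^k,0),\qquad(0,1),\qquad(i/\cos\pi\nu,\ i\tan\pi\nu).\tag{1.3}$$

**Corollary 1.** *Let $f$ be a newform and suppose also that $(pq,N)=1$. Put $x'=-q\bar p/(Nr)$ and $y'=q\overline{Nr}/p$. Then*
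$$M_f(p,r;q)-M_f(-q,r;p)-\psi(-p)\eta_fM_{f^\vee}(-p,q;Nr)=\psi(p)\eta_f\,\mathcal R,$$
*where*
$$\mathcal R=(-1)^kR^+(\tfrac12,f^\vee,x';iX)+\sum_\pm\beta_\pm R^\pm(\tfrac12,f^\vee,y';\mp iX).$$
*If $q\ge pr$, then for each $J\ge1$,*
$$\mathcal R=\sum_{1\le j<J}\frac{c_j(\frac12)}{(iX)^j}\Big((-1)^kL(\tfrac12+j,f^\vee,x')+\sum_\pm(\mp1)^j\beta_\pm L^\pm(\tfrac12+j,f^\vee,y')\Big)+O_{f,J}(X^{-J}).$$
*For holomorphic forms of even weight, the error vanishes when $J=k/2$. For Maass forms, it is $O_f(e^{-X})$ when $J=\lceil X\rceil$.*

For $N=1$, the holomorphic case is [DKT, Theorem 1.1]. The Maass case replaces their asymptotic series by an identity with no restriction on the sizes of $p,q,r$. It also identifies the coefficients of the series, which are bounded but do depend on $p,q,r$.

For a newform, Rankin–Selberg theory gives $\sum_{1\le n\le X}|\lambda_f(n)|^2\sim\kappa_fX$ with $\kappa_f>0$. Let $\mathcal N=\mathcal N_1+i\mathcal N_2$, where $\mathcal N_1,\mathcal N_2$ are independent standard real Gaussians.

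**Theorem B (Gaussian law at every modulus).** *Let $f$ be a newform of any of the three types, of any level and nebentypus. Let $a$ be uniform in $(\mathbb Z/q\mathbb Z)^\times$. As $q\to\infty$ through all integers,*
$$\frac{M_f(1,a;q)}{\sqrt{\kappa_f\log q}}=\frac{L(\frac12,f,a/q)}{\sqrt{\kappa_f\log q}}\longrightarrow\mathcal N$$
*in distribution and with all moments. In particular, for each integer $m\geq 1$,*
$$\frac1{\varphi(q)}\sum_{\substack{a\bmod q\\(a,q)=1}}|L(\tfrac12,f,a/q)|^{2m}\sim m!\,(2\kappa_f\log q)^m.$$

For an elliptic curve, the real and imaginary parts of $L(\frac12,f,a/q)$ are constant multiples of the plus and minus modular symbols. We do not obtain a rate of convergence.

Together, the two theorems also give the law when the twist is fixed and the modulus varies.

**Corollary 2.** *Let $f$ be a newform, $(p,Nr)=1$ and $Q\ge pr$. Let $q$ be uniform among the integers in $(Q,Q+Npr]$ coprime to $Npr$. As $pr\to\infty$, uniformly in $Q$,*
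$$M_f(p,r;q)/\sqrt{\kappa_f\log pr}\longrightarrow\mathcal N\quad\text{in distribution.}$$

To prove Theorem B we split the moment into a function of $a$ and a function of $\bar a$. Each is Gaussian (§5). Apart from a part of small variance, each is also nearly constant on intervals of length $q^{\varepsilon/2}$. In §4 we show that this forces independence, for every modulus $q$.

## 2. The functional equation and the kernel

Let $\sigma=\begin{pmatrix}a&b\\p&d\end{pmatrix}\in SL_2(\mathbb Z)$ with $p>0$. Put $\gamma=\sigma\operatorname{diag}(N^{1/2},N^{-1/2})$ and
$$g=f_\sigma=f|\gamma,\qquad c=p\sqrt N,\qquad y=a/p,\qquad y'=-d/(Np).$$
Then $\gamma^{-1}(y+iz)=y'+i/(c^2z)$. The next lemma is classical. We derive it to fix the normalisations.

**Lemma 3.** *The functions $L^\pm(s,f,y)$ are entire, of polynomial growth in vertical strips, and*
$$L(s,f,y)=c^{1-2s}\sum_\pm G_\pm(s)L^\pm(1-s,g,y').\tag{2.1}$$

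*Proof.* We have $f(y+it/c)=i^kg(y'+i/(ct))$. Both sides decay rapidly as $t\to0$ and $t\to\infty$. Integrate against $t^{s-1/2}\,dt/t$.

In the holomorphic case this gives (2.1) with the single factor $i^k(2\pi)^{2s-1}\Gamma(1-s+\nu)/\Gamma(s+\nu)$. This factor equals $G_+(s)$ by the reflection formula, and $G_-=0$.

For Maass forms put $L^e=L^++L^-$, $L^o=L^+-L^-$ and $\Gamma_{\mathbb R}(s)=\pi^{-s/2}\Gamma(s/2)$. We use
$$\int_0^\infty K_\mu(2\pi t)t^{s-1}dt=\tfrac14\Gamma_{\mathbb R}(s+\mu)\Gamma_{\mathbb R}(s-\mu),$$
$$\rho_j(s):=\frac{\Gamma_{\mathbb R}(1-s+j)}{\Gamma_{\mathbb R}(s+j)}=2(2\pi)^{s-1}\Gamma(1-s)\sin\frac{\pi(s+j)}2\qquad(j=0,1).$$
A star will denote the value at $(1-s,g,y')$, multiplied by $c^{1-2s}$.

For $k=0$, apply the integration to $f$ and to $(\Im z)\,\partial f/\partial(\Re z)$. The second function transforms along the geodesic with the factor $-1$. We get
$$L^e=\rho_0(s+\nu)\rho_0(s-\nu)L^{e*},\qquad L^o=-\rho_1(s+\nu)\rho_1(s-\nu)L^{o*}.$$

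For $k=1$, lowering gives the form $\tilde f=\nu^{-1}\big(\frac12+(z-\bar z)\partial_{\bar z}\big)f$ of weight $-1$. By the Bessel recurrences, its expansion is that of $f$ with $W(t)$ replaced by $W(-t)$. Along the geodesic, $f\pm\tilde f$ transforms into $i(g\mp\tilde g)$. Hence
$$L^e=i\rho_1(s+\nu)\rho_0(s-\nu)L^{o*},\qquad L^o=i\rho_0(s+\nu)\rho_1(s-\nu)L^{e*}.$$

In each case, half the sum of the two equations is (2.1). The Mellin transforms are entire and bounded in vertical strips. The remaining claims follow from Stirling's formula and the Phragmén–Lindelöf principle. ∎

We use two representations of the kernel [DLMF, 13.4.4 and 13.4.17]:
$$\Psi_s(Z)=\frac1{\Gamma(s+\nu)}\int_0^\infty e^{-t}t^{s+\nu-1}(1+t/Z)^{\nu-s}dt,\tag{2.2}$$
$$\Psi_s(Z)=\frac1{2\pi i}\int_{(1/2)}\frac{\Gamma(w)\Gamma(s+\nu-w)\Gamma(s-\nu-w)}{\Gamma(s+\nu)\Gamma(s-\nu)}Z^wdw.\tag{2.3}$$
The first holds for $\Re(s+\nu)>0$ and $|\arg Z|<\pi$. The second holds for $\Re(s\pm\nu)>\frac12$ and $|\arg Z|<\frac{3\pi}2$.

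We also need the connection formula
$$\Psi_{1-s}(e^{i\pi}Z)-\Psi_{1-s}(e^{-i\pi}Z)=\frac{2\pi i\,e^{-Z}Z^{1-2s}\,\Psi_s(Z)}{\Gamma(1-s+\nu)\Gamma(1-s-\nu)}.\tag{2.4}$$
By analytic continuation it suffices to check it for $Z>0$ and $\Re\nu$ large. By (2.2), the left side is then
$$\frac{2i\sin\pi(s+\nu)}{\Gamma(1-s+\nu)}\int_Z^\infty e^{-t}t^{\nu-s}(t/Z-1)^{s+\nu-1}dt.$$
Substituting $t\mapsto t+Z$ and using (2.2) again gives (2.4).

## 3. Proof of Theorem A

As in [B, DKT], we use a Mellin transform and the functional equation. We work inside the upper half-plane, where the integrals converge exponentially. The third moment then appears as the jump (2.4).

Keep the notation of §2. For $\Im x>0$, define $L(s,f,x)$ and $R^+(s,g,x;Z)$ by the same series as before. They now converge for all $s$. Let $-\pi/2<\arg z\le0$, and put
$$x=y+iz,\qquad Z=\frac{2\pi}{c^2z},\qquad x'=\gamma^{-1}x=y'+\frac{iZ}{2\pi}.$$
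Mellin inversion, followed by a contour shift that Lemma 3 permits, gives for every $s$
$$L(s,f,y+iz)=\frac1{2\pi i}\int_{(1/2)}\Gamma(w)(2\pi z)^{-w}L(s+w,f,y)\,dw.\tag{3.1}$$

Suppose first that $\Re s<-1-|\nu|$. Insert (2.1) and expand the dual Dirichlet series, which converge absolutely. The integrand decays exponentially because $|\arg z|<\pi/2$. So we may integrate termwise using (2.3):
$$\begin{aligned}c^{2s-1}L(s,f,x)={}&G_-(s)\sum_{n\ge1}\frac{\lambda_g(-n)e(-ny')}{n^{1-s}}\Psi_{1-s}(nZ)\\&-\Omega(s)\sum_{n\ge1}\frac{\lambda_g(n)e(ny')}{n^{1-s}}\Big(e^{-i\pi s}\Psi_{1-s}(e^{-i\pi}nZ)+(-1)^ke^{i\pi s}\Psi_{1-s}(e^{i\pi}nZ)\Big).\end{aligned}$$

Use (2.4) to eliminate $\Psi_{1-s}(e^{i\pi}nZ)$. The coefficient of $\Psi_{1-s}(e^{-i\pi}nZ)$ becomes $G_+(s)$. Since $e(ny')e^{-nZ}=e(nx')$, the jump contributes to $L(s,f,x)$ the term
$$\omega_z\sum_{n\ge1}\lambda_g(n)e(nx')n^{-s}\Psi_s(nZ),\qquad\omega_z=(-1)^k(icz)^{2s-1}.$$
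Write $\Psi=1+(\Psi-1)$ in all three sums and use (2.1) once more. We obtain
$$\begin{aligned}&L(s,f,x)-L(s,f,y)-\omega_zL(s,g,x')=\omega_zR^+(s,g,x';Z)\\&\qquad+c^{1-2s}\big(G_+(s)R^+(1-s,g,y';e^{-i\pi}Z)+G_-(s)R^-(1-s,g,y';Z)\big).\end{aligned}\tag{3.2}$$
Both sides are meromorphic in $\Re s<1$, so (3.2) holds there.

Now fix $s$ with $0<\Re s<1$, not a pole of $G_\pm$. Take $z=t-ir/(pq)$ and let $t\downarrow0$. Then $Z\to iX$, $\omega_z\to\omega$, and $x'$ tends to the rational number in the theorem. Also $y\equiv-\bar qr/p \pmod 1$, and
$$x\to\frac{(aq+r)/p}q\equiv\frac{\bar pr}q\pmod1.$$

The right side of (3.2) converges by (1.2) and dominated convergence. On the left, $x$ and $x'$ approach the real axis perpendicularly. For any cusp form $h$ and any rational $x_0$, moving the contour in the analogue of (3.1) to $\Re w=-\frac12$ gives
$$L(s,h,x_0+iz)=L(s,h,x_0)+O_{s,h,x_0}(|z|^{1/2})\qquad(|\arg z|\le\pi/4).$$
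So the left side converges to the required expression. This proves Theorem A in the strip, and hence everywhere. ∎

**Proof of Corollary 1.** Since $(p,N)=1$, we may choose $\sigma$ with $N\mid d$. Then $\sigma=\begin{pmatrix}-b&a\\-d&p\end{pmatrix}\sigma_0$, so $g=\psi(p)\eta_ff^\vee$. Also $\psi(-1)=(-1)^k$.

The congruence $dr\equiv-q\pmod p$ identifies $y'$ modulo 1. The congruence $p\cdot Nrx'=-dr-q\equiv-q\pmod{Nr}$ identifies $x'$. This proves the identity, and (1.2) gives the expansion. For holomorphic forms of even weight, (2.2) shows that $\Psi_{1/2}$ is a polynomial in $1/Z$ of degree $k/2-1$.

For Maass forms, apply Taylor's theorem to $(1+t/Z)^{\nu-1/2}$ in (2.2). For imaginary $Z$ we have $|1+t/Z|\ge1$. So the error in (1.2) at $s=\frac12$ is, uniformly in $J\ge1$,
$$\ll_\nu\frac{\Gamma(J+\frac12-\Re\nu)\Gamma(J+\frac12+\Re\nu)}{J!\,|Z|^J}\le\frac{(J-1)!}{|Z|^J}.$$
Put $Z=\pm inX$, sum over $n$, and use Stirling's formula with $J=\lceil X\rceil$. ∎

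## 4. Independence of a residue and its inverse

A star on a sum restricts it to reduced residues.

**Theorem C.** *Fix $0<\varepsilon<1$ and $N\ge1$. There is $\delta>0$ with the following property. Let $F_1,F_2:\mathbb Z/q\mathbb Z\to\mathbb C$ be bounded by 1, and suppose that for all $a$,*
$$|F_1(a+1)-F_1(a)|\le q^{-\varepsilon},\qquad|F_2(a+N)-F_2(a)|\le q^{-\varepsilon}.$$
*Then*
$$\sum_{a\bmod q}^*F_1(a)F_2(\bar a)=\frac1q\sum_{a\bmod q}F_1(a)\sum_{d\bmod q}^*F_2(d)+O_{\varepsilon,N}(q^{1-\delta}).$$

For prime $q$, estimates of this kind were derived from Helfgott's product theorem [H] by Shkredov [Sh] and by Moshchevitin, Murphy and Shkredov [MMS]. Zhang's preprint [Z] on Zaremba's conjecture derives a closely related count for all $q$ from a general expansion theory.

We give a short independent proof using the Bourgain–Gamburd method [BG]. Our measures live on intervals of unipotent elements, and this lets the divisor bound replace the sum-product theorem.

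Put $R=\mathbb Z/q\mathbb Z$, $\mathbf G=SL_2(R)$, and
$$u(s)=\begin{pmatrix}1&s\\0&1\end{pmatrix},\qquad v(t)=\begin{pmatrix}1&0\\t&1\end{pmatrix}.$$
Write $\tau(q)$ and $\omega(q)$ for the numbers of divisors and of prime divisors of $q$. A *$K$-approximate group* is a symmetric set $A\ni1$ such that $A^2$ is covered by $K$ left translates of $A$. Then $A^m$ is covered by $K^{m-1}$ left translates.

**Lemma 4.** *Let $P(s,t)=\alpha+\beta s+\gamma t+\delta st$, where the coefficients generate the unit ideal of $R$. Let $1\le L\le H$. The number of integer pairs $|s|,|t|\le H$ with $(P(s,t),q)>L^2$ is $O(\tau(q)H^2/L)$.*

*Proof.* Let $D(t)=\gcd(\alpha+\gamma t,\beta+\delta t,q)$. If $m\mid D(t)$, then $\gcd(\gamma,\delta,m)=1$, so $t$ is determined modulo $m$. Hence $D(t)>L$ for $O(\tau(q)H/L)$ values of $t$.

Fix any other $t$, and suppose $(P(s,t),q)=m>L^2$. Then $m'=(\beta+\delta t,m)$ divides $D(t)$, so $s$ is determined modulo $m/m'>L$. Sum over $m\mid q$. ∎

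**Proposition 5.** *For $0<\varepsilon<1$ there is $C=C(\varepsilon)$ such that the following holds for all sufficiently small $\eta>0$ and all $q\ge q_0(\varepsilon,\eta)$. Let $K=q^\eta$ and $q^\varepsilon\le H\le q$. Let $S,T\subset[-H,H]$ be sets of at least $H/K$ integers. Then every $K$-approximate group $A\subset\mathbf G$ containing $u(S)\cup v(T)$ satisfies $|A|\ge K^{-C}q^3$.*

*Proof.* Write $Y\lesssim Y'$ if $Y\le K^{O_\varepsilon(1)}Y'$. Then $4^{\omega(q)}\lesssim1$, and every nonzero integer of size $q^{O_\varepsilon(1)}$ has $\lesssim1$ divisors. We take $\eta$ so small that every power of $K$ below is less than $H^{1/2}$.

Call $x\in R$ *regular* if $(x,q)\le K^8$. Multiplication by a regular element is at most $K^8$-to-one. Apply Lemma 4 with $L=K^4$ to $P=s$ and $P=t$. After discarding at most half of $S$ and of $T$, we may assume that all their elements are regular, and so nonzero. The same lemma gives:

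$(*)$ For each $P$ as in Lemma 4, $P(s,t)$ is regular for at least nine tenths of the pairs in $S\times T$.

Put
$$I=\{x\in R:u(x)\in A^2\},\qquad J=\{x\in R:v(x)\in A^2\}.$$
These sets are symmetric and contain the reductions of $S$ and $T$ respectively. If $u(x)$ and $u(x')$ lie in the same left translate of $A$, then $x-x'\in I$. Hence $I+I$ is covered by $K^3$ translates of $I$. Transposition interchanges the roles of $(S,I)$ and $(T,J)$.

**Step 1: $|I|,|J|\gtrsim|A|^{1/3}$.** This is an inequality of Larsen–Pink type.

Let $\mathcal O=Ae_1\subset R^2$. The stabiliser of $e_1$ is $u(R)$, so $|A|\le|\mathcal O||I|$. It therefore suffices to prove $|\mathcal O|^3\lesssim|A|^2$.

Write $[x,x']=\det(x,x')$. For primitive vectors $x=(\xi_1,\xi_2)^\top$ and $x'=(\xi_1',\xi_2')^\top$,
$$[x,u(s)v(t)x']=(\xi_1\xi_2'-\xi_2\xi_1')-\xi_2\xi_2's+\xi_1\xi_1't-\xi_2\xi_1'st.$$
The coefficients generate the same ideal as the four products $\xi_i\xi_j'$, which is the unit ideal.

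Take a triple in $\mathcal O^3$. Multiply its second and third members by independent random elements $u(s)v(t)$ with $(s,t)\in S\times T$. By $(*)$, all three pairwise determinants are regular with probability at least $7/10$. Fixing the best two multipliers, we obtain at least $|\mathcal O|^3/2$ triples $(x_1,x_2,x_3)\in(A^3e_1)^3$ for which all $D_{ij}=[x_i,x_j]$, $i<j$, are regular.

Fix $h\in S$ and define $E_xw=w+h[x,w]x$. Then $E_{ge_1}=gu(h)g^{-1}$. Send each of our triples to
$$(g_2,g_3)=(E_{x_1}^{-1}E_{x_2},\,E_{x_1}^{-1}E_{x_3})\in A^{14}\times A^{14}.$$
We show that the fibres of this map have size $\lesssim1$.

Given $(g_2,g_3)$, the vector $w=x_1$ solves the two quadratic equations
$$P_i(w):=\operatorname{tr}(E_wg_i)-2=\operatorname{tr}g_i-2+h[w,g_iw]=0\qquad(i=2,3).$$
We have
$$[w,g_iw]=[E_{x_1}w,E_{x_i}w]=h[x_1,w]^2-h[x_i,w]^2+h^2D_{1i}[x_1,w][x_i,w].$$
So the differential of $P_i$ at $x_1$ is $h^2D_{1i}[2x_i-hD_{1i}x_1,\,\cdot\,]$. The Jacobian determinant of $(P_2,P_3)$ at $x_1$ is therefore
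$$4h^4D_{12}D_{13}D_{23}.$$
Its greatest common divisor $m$ with $q$ satisfies $m\lesssim1$.

For fixed $m$, count solutions with this gcd prime by prime, after lifting $P_2,P_3$ to integer polynomials. Let $\ell^n\,\|\,q$ and $\ell^e\,\|\,m$.

- If $n\le2e$, there are at most $\ell^{2n}\le\ell^{4e}$ solutions modulo $\ell^n$.
- If $n>2e$, Hensel's lemma shows that each solution is congruent modulo $\ell^{n-e}$ to a nonsingular solution in $\mathbb Z_\ell^2$. By Bézout's theorem there are at most four of those. So there are at most $4\ell^{2e}$ solutions modulo $\ell^n$.

This gives at most $4^{\omega(q)}m^4$ solutions modulo $q$. Summing over $m$, there are $\lesssim1$ choices for $x_1$.

Once $x_1$ is known, so is $E_{x_i}=E_{x_1}g_i$, and hence so is $hx_ix_i^\top$. This determines the primitive vector $x_i$ modulo $q/(h,q)$ up to a square root of 1. So there are $\lesssim1$ choices for $x_2$ and $x_3$. Thus $|\mathcal O|^3\lesssim|A^{14}|^2\lesssim|A|^2$.

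**Step 2: many dilates of $I$ are commensurable.** Let $\mathcal A$ be the set of regular top-left entries of elements of $A^3$. For each $\alpha\in\mathcal A$, choose a matrix $g_\alpha\in A^3$ with that entry.

For $i\in I$ and $j\in J$, the matrix $v(j)g_\alpha u(i)\in A^7$ has top-left entry $\alpha$. Its off-diagonal entries are those of $g_\alpha$ increased by $\alpha i$ and $\alpha j$. So the map $(j,\alpha,i)\mapsto v(j)g_\alpha u(i)$ is at most $K^{16}$-to-one. By Step 1,
$$|\mathcal A|\lesssim\frac{|A|}{|I||J|}\lesssim|I|.$$

The top-left entry of $u(i)v(t)$ is $1+it$. By $(*)$, for each $i\in I$ it lies in $\mathcal A$ for at least half of all $t\in T$. Write $tI=\{ti:i\in I\}$. Since each $t\in T$ is regular,
$$\sum_{t\in T}|tI\cap(\mathcal A-1)|\gtrsim|T||I|.$$
By Cauchy–Schwarz, $\sum_{t,t'\in T}|tI\cap t'I|\gtrsim|T|^2|I|$. Each term is at most $|I|$. Hence there are $t_0\in T$ and $T'\subset T$, with $|T'|\gtrsim H$, such that $|tI\cap t_0I|\gtrsim|I|$ for all $t\in T'$.

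For such $t$ put $Y=tI\cap t_0I$. Then $|tI+Y|\le|I+I|\lesssim|Y|$. Take a maximal family of disjoint translates $x+Y$ with $x\in tI$. It shows that $tI$ is covered by $\lesssim1$ translates of $Y-Y\subset t_0(I+I)$. Hence $tI$ is covered by $\lesssim1$ translates of $t_0I$.

**Step 3: $|I|,|J|\gtrsim q$.** We multiply these dilations together, as in the sum-product arguments of Bourgain, Katz and Tao. Let $n=\lceil1/\varepsilon\rceil$ and $t_1,\dots,t_n\in T'$. By induction, $t_1\cdots t_nI$ is covered by $\lesssim1$ translates of $t_0^nI$.

One of these translates contains $t_1\cdots t_ns$ for $\gtrsim H$ elements $s\in S$. Taking differences gives $\gtrsim H$ integers $s'$, with $0<|s'|\le2H$, such that
$$t_1\cdots t_ns'\bmod q\ \in\ t_0^n(I+I).$$
Altogether there are $\gtrsim H^{n+1}$ such tuples $(t_1,\dots,t_n,s')$. By the divisor bound, their products give $\gtrsim H^{n+1}$ distinct integers of absolute value at most $2H^{n+1}$.

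Since $H^{n+1}\ge q$, each residue class modulo $q$ contains at most $5H^{n+1}/q$ of these integers. Thus $|I+I|\gtrsim q$, and so $|I|\gtrsim q$. By symmetry $|J|\gtrsim q$.

**Step 4.** At most $\tau(q)q/L$ residues $j$ have $(j,q)>L$. So $\gtrsim q$ elements $j\in J$ have $(j,q)\lesssim1$. For $i,i'\in I$, the matrix $u(i)v(j)u(i')\in A^6$ determines $j$, $ij$ and $i'j$. Therefore $|A|\gtrsim|A^6|\gtrsim q^3$. ∎

We use the weighted Balog–Szemerédi–Gowers theorem in the following form [T, §1.4].

> There is an absolute constant $C$ with the following property. Let $\mu$ be a symmetric probability measure on a finite group, let $K\ge2$, and suppose $\|\mu*\mu\|_2\ge K^{-1}\|\mu\|_2$. Then there are a $K^C$-approximate group $A$ and an element $x$ such that $|A|\le K^C\|\mu\|_2^{-2}$ and $\mu(xA)\ge K^{-C}$.

Here the norms are taken with counting measure.

**Proof of Theorem C.** We may assume that $q$ is large. Let $H=\lceil q^{\varepsilon/2}\rceil$. Let $\alpha$ and $\beta$ be the laws of $u(s)$ and $v(Nt)$, for uniform integers $s,t\in[-H,H]$. Put $\mu=\beta*\alpha*\alpha*\beta$, which is symmetric.

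*Flattening.* Let $\eta>0$ be small. Every probability measure on $\mathbf G$ has norm between $q^{-3/2}$ and 1. So for some $m=2^j$ with $j\le2/\eta$,
$$\|\mu^{*2m}\|_2\ge q^{-\eta}\|\mu^{*m}\|_2.$$
Apply the theorem just quoted to $\mu^{*m}$, obtaining $A$. Since $\mu^{*m}$ ends with the factors $\alpha*\beta$, there is $g\in\mathbf G$ such that $gu(s)v(Nt)\in A$ for a proportion at least $q^{-C\eta}$ of the pairs $(s,t)$.

Fix the most popular value of $s$, and separately the most popular value $t_0$ of $t$, and take quotients. This shows that the $q^{3C\eta}$-approximate group $v(Nt_0)A^2v(-Nt_0)$ contains $u(S)\cup v(T)$, where $S,T\subset[-2NH,2NH]$ have at least $q^{-C\eta}H$ elements each.

Proposition 5 now gives $|A|\ge q^{3-O_\varepsilon(\eta)}$. Choosing $\eta$ small in terms of $\varepsilon$, we obtain
$$\|\mu^{*m}\|_2^2\le q^{-3+\varepsilon/16},\qquad m=O_\varepsilon(1).$$

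*Large representations.* Let $\rho$ be an irreducible unitary representation of $\mathbf G$. Plancherel's formula gives
$$(\dim\rho)\,\|\rho(\beta)\rho(\alpha)\|^{4m}=(\dim\rho)\,\|\rho(\mu)\|^{2m}\le|\mathbf G|\,\|\mu^{*m}\|_2^2\le q^{\varepsilon/16}.$$
So there is $\delta=\delta(\varepsilon)\in(0,\varepsilon/4)$ such that $\|\rho(\beta)\rho(\alpha)\|\le q^{-\delta}$ whenever $\dim\rho\ge q^{\varepsilon/8}$.

*Small representations.* Suppose $\rho(u(1))$ has an eigenvalue $\zeta$ of order $r$. Conjugation by diagonal matrices shows that $\zeta^{x^2}$ is an eigenvalue for every $x\in R^\times$. Hence
$$\dim\rho\ge\varphi(r)2^{-\omega(r)-1}\gg r^{2/3}.$$
If $\dim\rho<q^{\varepsilon/8}$, it follows that $r\le q^{\varepsilon/4}$. Summing a geometric series, $\rho(\alpha)$ then has norm $O(q^{-\varepsilon/4})$ on the orthogonal complement of the $u(1)$-fixed vectors.

The two cases together show that, in any finite-dimensional unitary representation,
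$$\|\rho(\beta)\rho(\alpha)w\|\ll q^{-\delta}\|w\|\quad\text{for all }w\text{ orthogonal to the }u(1)\text{-fixed vectors}.\tag{4.1}$$

*Conclusion.* Subtracting a constant, assume that $F_1$ has mean zero and $|F_1|\le2$. Let $\rho$ be the representation on $\ell^2(\mathbb P^1(R))$. Define $w_1(a:1)=F_1(a)$ and $w_2(1:d)=\overline{F_2(d)}$, and extend both by zero. Then
$$\langle w_1,w_2\rangle=\sum_{a\bmod q}^*F_1(a)F_2(\bar a),\qquad\|w_i\|\ll q^{1/2}.$$
We have $u(s)(a:1)=(a+s:1)$ and $v(t)(1:d)=(1:d+t)$. So $w_1$ is orthogonal to the $u(1)$-fixed vectors, and the hypotheses on $F_1,F_2$ give
$$\langle w_1,w_2\rangle=\langle\rho(\alpha)w_1,\rho(\beta)w_2\rangle+O(Hq^{1-\varepsilon}).$$
By (4.1) this is $O(q^{1-\delta})$. ∎

## 5. A central limit theorem on the circle

Fix a smooth $V\ge0$, supported in $(\frac12,2)$, with $\sum_{j\in\mathbb Z}V(t/2^j)=1$ for $t>0$. For a cusp form $g$ and $b=(b_+,b_-)\in\mathbb C^2$, put
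$$\Delta_j(x)=\sum_{n\ne0}b_{\operatorname{sgn}n}\frac{\lambda_g(n)}{|n|^{1/2}}V\Big(\frac{|n|}{2^j}\Big)e(nx),\qquad S_J=S_J^{g,b}=\sum_{0\le j<J}\Delta_j.$$
Norms in this section are taken on $\mathbb R/\mathbb Z$.

We use two classical facts about $\Gamma\backslash PSL_2(\mathbb R)$, for $\Gamma=\Gamma_1(N)$, with its invariant probability measure. Put $\mathbf a(y)=\operatorname{diag}(y^{1/2},y^{-1/2})$.

- The horocycle flow $h\mapsto hu(t)$ is ergodic (Hedlund).
- For bounded continuous $\phi$, we have $\int_0^1\phi(u(x)\mathbf a(y))\,dx\to\int\phi$ as $y\to0$ (Sarnak [Sa]).

**Lemma 6.**

(a) *$\|\Delta_j\|_\infty\ll1$ and $\|\Delta_j'\|_\infty\ll2^j$.*

(b) *For every finite set $\mathcal J$ of indices and every $m\ge1$, $\|\sum_{j\in\mathcal J}\Delta_j\|_{2m}\ll_m|\mathcal J|^{1/2}$.*

(c) *For $\theta\in\mathbb C$, the limit $\mathcal V=\lim_{J\to\infty}J^{-1}\|\Re(\theta S_J)\|_2^2$ exists, and*
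$$\int_0^1\exp\big(iJ^{-1/2}\Re(\theta S_J(x))\big)dx\to e^{-\mathcal V/2}.$$
*Moreover $\mathcal V$ is unchanged when $g$ is replaced by $g_\sigma$.*

*Proof.* (a) Choose $y_0$ so that $W(y_0t)\ne0$ for $\frac12\le|t|\le2$. In the holomorphic case we require this only for $t>0$, and take $b_-=0$. Choose a Schwartz function $\varrho$ with
$$W(y_0t)\int\varrho(\xi)e(t\xi)\,d\xi=b_{\operatorname{sgn}t}V(|t|).$$
Then
$$\Phi_g(h)=\int\big(g|hu(\xi)\mathbf a(y_0)\big)(i)\,\varrho(\xi)\,d\xi$$
is a bounded continuous automorphic function on $SL_2(\mathbb R)$. The Fourier expansion of $g$ gives
$$\Delta_j(x)=\Phi_g(u(x)\mathbf a(2^{-j})).$$
This proves the first bound. Bernstein's inequality gives the second.

(b) We may assume that $\mathcal J$ lies in one residue class modulo 3. Let $Y_j=\Re\Delta_j$. Imaginary parts are treated in the same way.

The frequencies of $Y_j$ have absolute value in $(2^{j-1},2^{j+1})$. So any nonempty product of distinct $Y_j$ has mean zero, and $\int\prod_j(1+tY_j)=1$. Use $e^x\le(1+x)e^{x^2}$ for $|x|\le\frac12$, with $t=\pm c|\mathcal J|^{-1/2}$ and $c>0$ small. This gives $\int\exp(t\sum Y_j)\ll1$, which implies (b).

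(c) We use the product device of Salem and Zygmund [SZ]. Fix $\ell\ge3$, put $M=\lfloor J/\ell\rfloor$, and define blocks
$$Y_m=\Re\Big(\theta\sum_{j=m\ell}^{m\ell+\ell-3}\Delta_j\Big).$$
The gaps between blocks ensure that any nonempty product of distinct $Y_m$ has mean zero. By (b), uniformly in $\ell$,
$$\Big\|\Re(\theta S_J)-\sum_{0\le m<M}Y_m\Big\|_2^2\ll J/\ell+\ell.\tag{5.1}$$

We have $Y_m(x)^2=\phi(u(x)\mathbf a(2^{-m\ell}))$, where
$$\phi(h)=\Big(\Re\Big(\theta\sum_{j=0}^{\ell-3}\Phi_g(h\mathbf a(2^{-j}))\Big)\Big)^2.$$
This function is invariant under $h\mapsto-h$. Put $\mathcal V_\ell=\int\phi$ and $\phi_T(h)=T^{-1}\int_0^T\phi(hu(t))\,dt-\mathcal V_\ell$.

Let $m<m'$. In the integral on the left below, shift $x$ by $t2^{-m'\ell}$ and average over $t\in[0,T]$. By (a), the first factor changes by $O_\ell(T2^{-(m'-m)\ell})$. Hence
$$\Big|\int_0^1(Y_m^2-\mathcal V_\ell)(Y_{m'}^2-\mathcal V_\ell)\,dx\Big|\ll_\ell T2^{-(m'-m)\ell}+\int_0^1|\phi_T(u(x)\mathbf a(2^{-m'\ell}))|\,dx.$$
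As $m'-m\to\infty$, the right side tends to $\int|\phi_T|$. By ergodicity, this tends to 0 as $T\to\infty$. It follows that $J^{-1}\sum_{m<M}Y_m^2\to\mathcal V_\ell/\ell$ in $L^2$.

Now write
$$\exp\Big(\frac i{\sqrt J}\sum_{m<M}Y_m\Big)=\prod_{m<M}\Big(1+\frac{iY_m}{\sqrt J}\Big)\cdot\exp\Big(-\frac1{2J}\sum_{m<M}Y_m^2+O_\ell(J^{-1/2})\Big).$$
The product is $O_\ell(1)$ and has integral 1. So the integral of the left side tends to $e^{-\mathcal V_\ell/(2\ell)}$.

By (5.1) and orthogonality of the $Y_m$, the upper and lower limits of $J^{-1/2}\|\Re(\theta S_J)\|_2$ both equal $(\mathcal V_\ell/\ell)^{1/2}+O(\ell^{-1/2})$. So $\mathcal V$ exists and equals $\lim_{\ell\to\infty}\mathcal V_\ell/\ell$. Using (5.1) again and letting $\ell\to\infty$ gives the limit of the characteristic function.

Finally, $\Phi_{g|\gamma}(h)=\Phi_g(\gamma h)$. The mean of an automorphic function is unchanged by left translation and by passing to a subgroup of finite index. So $g$ and $g_\sigma$ have the same $\mathcal V_\ell$. ∎

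**Lemma 7.** *Let $f$ be a newform, let $g$ be $f$ or any $f_\sigma$, and let $b$ be $(1,0)$ or $\beta=(\beta_+,\beta_-)$. Then $\mathcal V=\frac12|\theta|^2\kappa_f\log2$.*

*Proof.* By Lemma 6(c) we may take $g=f$. We have
$$\|\Re(\theta S_J)\|_2^2=\tfrac12|\theta|^2\|S_J\|_2^2+\tfrac12\Re\Big(\theta^2\int_0^1S_J^2\Big).$$
By (1.3), $|b_+|^2+|b_-|^2=1$, and $b_-=0$ in the holomorphic case. A Maass newform satisfies $\lambda_f(-n)=\epsilon_f\lambda_f(n)$ with $\epsilon_f=\pm1$. So Parseval's identity and partial summation give $\|S_J\|_2^2\sim\kappa_fJ\log2$.

The integral of $S_J^2$ vanishes unless $b_+b_-\ne0$, which occurs only for Maass forms of weight 1. In that case $\overline{W(t)}=\operatorname{sgn}(t)W(t)$, so $\epsilon_{f^\vee}=-\epsilon_f$. Thus $f$ and $f^\vee$ are distinct newforms, and Rankin–Selberg theory gives $\sum_{1\le n\le X}\lambda_f(n)^2=o(X)$. By partial summation, $\int S_J^2=o(J)$. ∎

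## 6. Proof of Theorem B

Put $J=\lfloor\log_2q\rfloor$, and let $\mathbb E$ denote the average over $a\in(\mathbb Z/q\mathbb Z)^\times$.

For an integer $d$ with $\gcd(d,q,N)=1$, let $g_d=f_\sigma$, where $\sigma$ has bottom row congruent to $(q,d)$ modulo $N$. For $0\le I\le J$ define
$$A_I(a)=S_I^{f,(1,0)}\Big(\frac aq\Big),\qquad B_I(d)=S_I^{g_d,\beta}\Big(-\frac d{Nq}\Big).$$
Since $g_{d+q}(z)=g_d(z+1/N)$, the function $B_I$ has period $q$.

**Step 1: splitting the moment.** We claim that, uniformly in $a$ and $q$,
$$L(\tfrac12,f,a/q)=A_J(a)+B_J(\bar a)+O_f(1).\tag{6.1}$$

Let $V_0(t)=\sum_{j<0}V(t/2^j)$. This equals 1 on $(0,\frac12]$ and 0 on $[1,\infty)$. Its Mellin transform $\widetilde V_0$ decays rapidly on vertical lines, and its only pole is at 0, with residue 1. We have
$$A_J(a)=\frac1{2\pi i}\int_{(1)}\widetilde V_0(w)2^{Jw}L(\tfrac12+w,f,a/q)\,dw.$$
Move the contour to $\Re w=-1$ and apply (2.1) with $c=q\sqrt N$ and $d\equiv\bar a\pmod q$. This gives
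$$L(\tfrac12,f,a/q)=A_J(a)+\sum_\pm\sum_{n\ge1}\frac{\lambda_{g_d}(\pm n)}{\sqrt n}e\Big(\mp\frac{nd}{Nq}\Big)V_\pm\Big(\frac{n2^J}{Nq^2}\Big),$$
where
$$V_\pm(t)=-\frac1{2\pi i}\int_{(-1)}\widetilde V_0(w)G_\pm(\tfrac12+w)t^wdw.$$

The functions $G_\pm(\frac12+w)$ are holomorphic for $\Re w\le\delta_0$, for some $\delta_0>0$. Also $2^{2J}\asymp Nq^2$. Put
$$h_\pm(t)=V_\pm\big(t2^{2J}/(Nq^2)\big)-\beta_\pm V_0(t).$$
Using the lines $\Re w=\delta_0$ and $\Re w=-1$, we get
$$(t\tfrac d{dt})^ih_\pm(t)\ll_i\min(t^{\delta_0},t^{-1})\qquad(i\ge0).$$

The error in (6.1) is the double sum above with weight $h_\pm(n/2^J)$. Insert the partition $\sum_{j\ge0}V(n/2^j)=1$. After a smooth truncation, Fourier inversion gives
$$h_\pm(2^{j-J}t)=\int\varrho_j(\xi)e(t\xi)\,d\xi\quad(\tfrac12\le t\le2),\qquad\|\varrho_j\|_1\ll\min(2^{(j-J)\delta_0},2^{J-j}).$$
So the $j$-th piece is an integral against $\varrho_j$ of translates of a function $\Delta_j$. By Lemma 6(a) it is $O(\|\varrho_j\|_1)$. Summing over $j$ proves (6.1).

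**Step 2: moment bounds.** We claim that for fixed $m\geq1$ and $0\le I\le J$,
$$\mathbb E|A_J-A_I|^{2m}+\mathbb E|B_J-B_I|^{2m}\ll_m(J-I)^m+(\log q)^{2m/3}.\tag{6.2}$$

Let $J_1=J-\lfloor(\log q)^{1/3}\rfloor$. By Lemma 6(a), the pieces with $j\ge J_1$ total $O((\log q)^{1/3})$. So we may assume $I\le J_1$ and replace $J$ by $J_1$.

Let $q_0$ be the product of the primes dividing $q$ that are at most $(\log q)^{1/4}$. Then $\log q_0\ll(\log q)^{1/4}$. Also $\varphi(q_0)/q_0\ll\varphi(q)/q$. This follows from Mertens' theorem for the primes up to $\log q$, together with the fact that $q$ has at most $\log q$ larger prime factors.

For large $q$, the nonnegative trigonometric polynomial $P=|S_{J_1}-S_I|^{2m}$ has degree less than $q/q_0$. Its average over any $q/q_0$ equally spaced points of the circle therefore equals its integral. Relaxing $(a,q)=1$ to $(a,q_0)=1$ gives
$$\mathbb EP(a/q)\le\frac{\varphi(q_0)}{q_0}\frac q{\varphi(q)}\int_0^1P\ll(J-I)^m,$$
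by Lemma 6(b). For $B$, apply the same argument to $d$ modulo $Nq$ and to each of the finitely many forms $g_d$. This proves (6.2).

**Step 3: independence.** Fix $0<\varepsilon<1$ and $\theta\in\mathbb C$. Put $I=\lfloor(1-\varepsilon)J\rfloor$ and
$$F_1(a)=\exp\Big(\frac{i\Re(\theta A_I(a))}{\sqrt{\kappa_f\log q}}\Big),\qquad F_2(d)=\exp\Big(\frac{i\Re(\theta B_I(d))}{\sqrt{\kappa_f\log q}}\Big).$$
Set $F_2(d)=0$ when $\gcd(d,q,N)>1$.

By Lemma 6(a), $\|S_I'\|_\infty\ll q^{1-\varepsilon}$. Also $g_{d+N}=g_d$. So the hypotheses of Theorem C hold for large $q$, and
$$\mathbb EF_1(a)F_2(\bar a)=\Big(\frac1q\sum_{a\bmod q}F_1(a)\Big)\,\mathbb EF_2+o(1).\tag{6.3}$$

The sum of a $C^1$ function $P$ over $n$ equally spaced points of the circle is $n\int P+O(\|P'\|_\infty)$. By Lemmas 6(c) and 7, the first factor on the right of (6.3) therefore tends to $e^{-(1-\varepsilon)|\theta|^2/4}$.

For the second factor, average over $d\bmod Nq$ and split into classes $d_0\bmod N$ with $\gcd(d_0,q,N)=1$. On such a class, $F_2(d)=P_{d_0}(d/(Nq))$, where $\|P_{d_0}'\|_\infty\ll q^{1-\varepsilon}$. By the same two lemmas, $\int P_{d_0}\to e^{-(1-\varepsilon)|\theta|^2/4}$, uniformly in $d_0$.

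Detect $(d,q)=1$ by Möbius inversion. For each $e\mid q$, the conditions $e\mid d$ and $d\equiv d_0\pmod N$ define either the empty set or a set of equally spaced points. So replacing each $P_{d_0}$ by its integral changes the sum by $O(\tau(q)q^{1-\varepsilon})=o(\varphi(q))$. Hence (6.3) tends to $e^{-(1-\varepsilon)|\theta|^2/2}$.

**Step 4: conclusion.** By (6.1), (6.2) with $m=1$, and Step 3,
$$\limsup_{q\to\infty}\Big|\mathbb E\exp\Big(\frac{i\Re(\theta L(\frac12,f,a/q))}{\sqrt{\kappa_f\log q}}\Big)-e^{-(1-\varepsilon)|\theta|^2/2}\Big|\ll_f|\theta|\sqrt\varepsilon.$$
Let $\varepsilon\to0$. Lévy's continuity theorem gives convergence in distribution to $\mathcal N$. By (6.1) and (6.2) with $I=0$, every normalised absolute moment is bounded. So all moments converge. ∎

**Proof of Corollary 2.** Corollary 1 with $J=1$ gives
$$M_f(p,r;q)=L\Big(\frac12,f,-\frac{\bar qr}p\Big)+\psi(-p)\eta_f\,L\Big(\frac12,f^\vee,-\frac{q\bar p}{Nr}\Big)+O_f(1).$$
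By the Chinese remainder theorem, the two fractions are independent. They are uniform among the reduced fractions with denominators $p$ and $Nr$ respectively. Also $\kappa_{f^\vee}=\kappa_f$, $|\psi(-p)\eta_f|=1$, and $\mathcal N$ is rotation invariant.

Any sequence with $pr\to\infty$ has a subsequence on which $\log p/\log pr$ converges and each of $p,r$ is either bounded or tends to infinity. A bounded denominator contributes $O(1)$, and Theorem B applies to an unbounded one. The variances add, and $\log p+\log(Nr)\sim\log pr$. So the limit along every such subsequence is $\mathcal N$. ∎
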